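# Towers of Hasse–Witt invariant zero and new lower bounds for Ihara's constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every finite field we construct an asymptotically good Galois tower of curves of Hasse–Witt invariant zero. These towers improve the best known lower bound for Ihara's constant $A(q)$ for every $q=p^{2m+1}$ with $m\ge1$, and for every prime $q\le13$. For example, $A(2)\ge1/3$ and $A(8)\ge28/17$, so the conjecture $A(8)=3/2$ is false. We also settle the open case $q=125$ of the comparison between algebraic geometry codes and the Gilbert–Varshamov bound. For square $q$ the towers attain the Drinfeld–Vlăduţ bound, so the $p$-torsion limit of Cascudo, Cramer and Xing is zero.

## 1. Introduction

Let $q$ be a power of a prime $p$. For a function field $F$ with full constant field $\mathbb F_q$, let $N(F)$ be its number of rational places, $g(F)$ its genus, and $\gamma(F)$ its Hasse–Witt invariant, or $p$-rank. Ihara's constant is
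$$A(q)=\limsup_{g(F)\to\infty}N(F)/g(F).$$

### Previous results

Drinfeld and Vlăduţ [DV] proved $A(q)\le\sqrt q-1$. Equality holds for square $q$ [I, TVZ]. No other value of $A(q)$ is known; see Beelen's survey [B].

For $m\ge1$, the best known lower bound is that of Bassa, Beelen, Garcia and Stichtenoth [BBGS1]:
$$A(p^{2m+1})\ge2\left(\frac1{p^m-1}+\frac1{p^{m+1}-1}\right)^{-1}.\tag{1}$$
The case $m=1$ is Zink's bound of 1985 [Z]. It gives $A(8)\ge3/2$, and [B, §2.1] records that equality is sometimes conjectured. These results give codes beating the Gilbert–Varshamov bound for all non-prime $q\ge49$, except possibly $q=125$ [BBGS2].

For prime fields the best bounds come from class field towers. They are listed in the table below.

Cascudo, Cramer and Xing [CCX] defined the torsion limit $J_r(q,\lambda)$. It is the infimum of $\liminf g(F)^{-1}\log_q|\mathrm{Cl}^0(F)[r]|$ over families with $g(F)\to\infty$ and $\lim N(F)/g(F)\ge\lambda$. They left its determination open, and proved for square $q$ that
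$$J_p(q,\sqrt q-1)\le\frac1{(\sqrt q+1)\log_pq}.$$
Anbar, Stichtenoth and Tutdere [AST] constructed further good towers over square fields with small $\gamma/g$. I know of no earlier good tower with $\gamma/g\to0$.

### New results

Put $\Lambda(q)=\sqrt q-1$ for square $q$, and $\Lambda(2)=1/3$. For any other $q$, write $q=p^{2m+1}$, $a=p^m$, $b=p^{m+1}$, and put
$$\Lambda(q)=\begin{cases}\dfrac{2(q-1)}{\max\{4a+2,\ b+3+(b+1)/q\}}&p\text{ odd},\ m\ge0,\\[3mm]\dfrac{4(q-1)}{3b+5}&p=2,\ m\ge1.\end{cases}$$

**Theorem 1.** For every $q$ there are finite Galois $p$-extensions $F_1\subseteq F_2\subseteq\cdots$ of $\mathbb F_q(x)$, with full constant field $\mathbb F_q$, such that
$$g(F_n)\to\infty,\qquad\gamma(F_n)=0\ \text{ for all }n,\qquad\liminf_{n\to\infty}\frac{N(F_n)}{g(F_n)}\ge\Lambda(q).$$
In particular, $A(q)\ge\Lambda(q)$.

**Corollary 2.**

1. Inequality (1) is strict for every $p$ and every $m\ge1$. In particular, $A(8)>3/2$.
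2. Algebraic geometry codes over $\mathbb F_{125}$ beat the asymptotic Gilbert–Varshamov bound on an interval of relative distances.
3. $J_p(q,\Lambda(q))=0$ for every $q$. In particular, $J_p(q,A(q))=0$ for every square $q$.

Decimals in the following table are truncated.

| $q$ | previous bound | $\Lambda(q)$ | $\sqrt q-1$ |
|---|---|---|---|
| 2 | 0.3169 [DM] | 1/3 = 0.3333 | 0.414 |
| 3 | 0.4928 [DM] | 6/11 = 0.5454 | 0.732 |
| 5 | 8/11 = 0.727 [Te, AM] | 20/23 = 0.869 | 1.236 |
| 7 | 12/13 = 0.923 [H] | 14/13 = 1.076 | 1.645 |
| 11 | 8/7 = 1.142 [H] | 110/83 = 1.325 | 2.316 |
| 13 | 4/3 = 1.333 [LM] | 52/37 = 1.405 | 2.605 |
| 8 | 1.5 [Z] | 28/17 = 1.647 | 1.828 |
| 27 | 3.2 [Z] | 26/7 = 3.714 | 4.196 |
| 32 | 4.2 [BBGS1] | 124/29 = 4.275 | 4.656 |
| 125 | 6.857 [Z] | 8.791 | 10.180 |
| 343 | 10.666 [Z] | 13.117 | 17.520 |

We do not determine $A(q)$ for any non-square $q$. For primes $p\ge17$ we claim no new record for $A(p)$.

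### Method and credit

The starting point is the observation behind Cramer and Xing's improvement of the Hasse–Weil bound [CX]. The cover $y^p-y=f(x)$, with $f$ a polynomial, ramifies at only one point, so the Deuring–Shafarevich formula forces its Hasse–Witt invariant to vanish. They use this to bound point counts from above. We instead stack infinitely many such one-point covers to bound point counts from below.

We organize the equations as one Lang equation [L], and bound the different independently of the size of its matrix. This estimate is inspired by Fontaine's ramification bound [F] and by the known relation between ramification and radii of convergence. We prove it from scratch. The $2\times2$ example is modelled on the representation at infinity of a rank two Drinfeld module [Y]. The improvements for odd $p$, and for $q=2^{2m+1}\ge8$, come from the affine root systems $A_2^{(2)}$ and $E_6^{(1)}$.

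## 2. The general construction

Write $q=ab$, where $a,b\ge1$ are powers of $p$. Let $X(t),Y(t)\in\mathrm{GL}_d(\mathbb F_p[T,t])$. Consider the alternating products with $k$ factors
$$G_k=\cdots Y(t_3)X(t_2)Y(t_1),\qquad H_k=\cdots X(t_3)Y(t_2)X(t_1).$$
Give $T$ degree zero, and assign degrees to $t_1,t_2,t_3,t_4,\dots$ as follows:
$$\text{for }G_k:\quad\frac1b,\ \frac1q,\ \frac1{bq},\ \frac1{q^2},\dots\qquad\qquad\text{for }H_k:\quad\frac1a,\ \frac1q,\ \frac1{aq},\ \frac1{q^2},\dots$$
In both cases $\deg t_{i+2}=(\deg t_i)/q$. If a monomial $\prod t_i^{n_i}$ has $n_i\le r$ for odd $i$ and $n_i\le s$ for even $i$, then its degree is at most
$$\frac{ra+s}{q-1}\quad\text{for }G_k,\qquad\qquad\frac{rb+s}{q-1}\quad\text{for }H_k.\tag{2}$$

**Proposition 3.** Let $\kappa>0$, and assume the following.

- **(H1)** $X(s+t)=X(s)X(t)$ and $Y(s+t)=Y(s)Y(t)$. Both matrices are upper unitriangular modulo $T$.
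- **(H2)** $X(1)Y(1)$ has infinite order in $\mathrm{GL}_d(\mathbb F_p[T])$.
- **(H3)** For all $j,k\ge1$, the entries of the coefficient of $\varepsilon^j$ in $G_kX(\varepsilon)G_k^{-1}$ and in $H_kY(\varepsilon)H_k^{-1}$ have degree at most $j\kappa$.

Then there is a tower as in Theorem 1 with $\liminf N(F_n)/g(F_n)\ge2/\kappa$.

**Proof.** Put $K=\mathbb F_q(x)$. Let $\sigma$ denote the operation of raising every entry of a matrix to the $q$th power.

*Step 1: the fields.* Fix $n$. Using the action on $(\mathbb F_p[T]/T^n)^d$, regard $X(t)$ and $Y(t)$ as $dn\times dn$ matrices over $\mathbb F_p[t]$. By (H1) they are upper unitriangular when the basis is ordered by decreasing powers of $T$. Put
$$M=X(x)Y(x^a).$$
Since $M\equiv1\pmod x$, the limit
$$U=\lim_{k\to\infty}\bigl(M\,\sigma(M)\cdots\sigma^k(M)\bigr)^{-1}$$
exists over $\mathbb F_q[[x]]$. It is unitriangular and satisfies
$$\sigma(U)=UM.\tag{3}$$
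Let $F_n\subset\mathbb F_q((x))$ be the field generated over $K$ by the entries $u_{ij}$ of $U$. Reduction modulo $T^n$ shows that $F_n\subseteq F_{n+1}$. Put $D_n=[F_n:K]$.

For $i<j$, equation (3) reads
$$u_{ij}^q-u_{ij}=\sum_{i\le h<j}u_{ih}M_{hj}.$$
By induction on $j-i$, the $u_{ij}$ are integral over $\mathbb F_q[x]$. These Artin–Schreier equations have derivative $-1$. Hence $F_n/K$ is finite, separable, and unramified outside $x=\infty$.

Let $\tau$ be a $K$-embedding of $F_n$ into an algebraic closure of $F_n$. By (3), the unitriangular matrix $C_\tau=\tau(U)U^{-1}$ is fixed by $\sigma$, so it has entries in $\mathbb F_q$. Thus $F_n/K$ is Galois, and $\tau\mapsto C_\tau^{-1}$ embeds its group in a $p$-group.

The inclusion $F_n\subset\mathbb F_q((x))$ gives a rational place above $x=0$. So the full constant field is $\mathbb F_q$, the place $x=0$ splits completely, and
$$N(F_n)\ge D_n.\tag{4}$$

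*Step 2: the Hasse–Witt invariant.* Extend constants to $\overline{\mathbb F}_q$, which does not change the Galois group. A proper inertia subgroup at infinity would lie in a normal subgroup of index $p$. This would give a connected unramified cover of $\mathbb P^1$ of degree $p$, contradicting Riemann–Hurwitz. Hence infinity is totally ramified. Let $P$ be the place of $F_n$ above it.

For a Galois $p$-extension $E'/E$ of function fields over $\overline{\mathbb F}_q$, the Deuring–Shafarevich formula states that
$$\gamma(E')-1=[E':E](\gamma(E)-1)+\sum_Q(e_Q-1),$$
where $Q$ runs over the places of $E'$. As in [CX], it gives $\gamma(F_n)-1=-D_n+(D_n-1)$. So $\gamma(F_n)=0$.

*Step 3: the tower is infinite.* Reduce $U$ at a place above $x=1$, of residue degree $f\le D_n$. By (3),
$$\overline U=\sigma^f(\overline U)=\overline U\,(X(1)Y(1))^f.$$
Thus the order of $X(1)Y(1)$ modulo $T^n$ is at most $D_n$. By (H2), $D_n\to\infty$. By (4) and the Hasse–Weil bound, $g(F_n)\to\infty$.

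It remains to prove
$$2g(F_n)-1\le\kappa D_n.\tag{5}$$

*Step 4: a norm estimate.* Let $\Omega\supset F_n$ be a complete algebraically closed field whose absolute value induces $P$. Then $|x|>1$. Fix $0<\rho<|x|^{-\kappa}$, and put $\eta=\rho|x|^\kappa<1$. Define
$$\mathcal B=\Bigl\{\sum c_iz^i\in\Omega[[z]]:\ |c_i|\rho^i\to0\Bigr\},\qquad\Bigl\|\sum c_iz^i\Bigr\|=\max_i|c_i|\rho^i.$$
The ring $\mathcal B$ is complete, and this Gauss norm is multiplicative. For matrices we use the largest norm of an entry, which is submultiplicative.

Put $E=U\,M(x+z)M(x)^{-1}U^{-1}$. We claim that
$$\|E-1\|\le\eta.\tag{6}$$
By (H1) and the identity $(x+z)^a=x^a+z^a$, we have $E=E_1E_2$, where
$$E_1=UX(z)U^{-1},\qquad E_2=UX(x)\,Y(z^a)\,(UX(x))^{-1}.$$
Iterating (3) backwards in $\Omega$ gives
$$U=\sigma^{-k}(U)\,W,\qquad W=\sigma^{-k}(M)\cdots\sigma^{-1}(M).$$
Here $\sigma^{-i}(M)=X(x^{1/q^i})Y(x^{a/q^i})$. Therefore:

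- $W$ is $G_{2k}$ evaluated at $t_i=x^{\deg t_i}$, with the degrees for $G$;
- $WX(x)$ is $H_{2k+1}$ evaluated at $t_i=(x^a)^{\deg t_i}$, with the degrees for $H$.

Hypothesis (H3) now gives
$$\|WX(z)W^{-1}-1\|\le\max_{j\ge1}\eta^j=\eta,$$
$$\|WX(x)Y(z^a)(WX(x))^{-1}-1\|\le\max_{j\ge1}\eta^{aj}\le\eta.$$
Conjugation by $\sigma^{-k}(U)$ multiplies norms by at most $(\|U\|\|U^{-1}\|)^{1/q^k}$. Letting $k\to\infty$ with $n$ fixed, we obtain $\|E_i-1\|\le\eta$ for $i=1,2$. This proves (6).

*Step 5: Taylor series converge.* Since $F_n/K$ is separable, Hensel's lemma gives a unique $\mathbb F_q$-algebra homomorphism $\theta:F_n\to F_n[[z]]$ with $\theta(x)=x+z$ and $\theta(y)\equiv y\pmod z$ for all $y$. The coefficient of $z$ in $\theta(y)$ is $dy/dx$. We show that $\theta(F_n)\subset\mathcal B$.

Put $V=\theta(U)U^{-1}$. Then $V\equiv1\pmod z$, and (3) gives $\sigma(V)=VE$. Consequently
$$V\equiv\sigma^{k-1}(E)^{-1}\cdots\sigma(E)^{-1}E^{-1}\pmod{z^{q^k}}.$$
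By (6), $\|\sigma^i(E)^{-1}-1\|\le\eta^{q^i}$. So these products converge over $\mathcal B$, and their limit is $V$. Hence $\theta(U)=VU$ has entries in $\mathcal B$.

For nonzero $h\in\mathbb F_q[x]$ we have $\|h(x+z)-h(x)\|<|h(x)|$, because $\rho<|x|$. So $\theta(h)$ is a unit of $\mathcal B$, and $\theta(K)\subset\mathcal B$. The $u_{ij}$ generate $F_n$ as a $K$-algebra, so $\theta(F_n)\subset\mathcal B$.

*Step 6: the genus.* Let $\pi\in F_n$ be a uniformizer at $P$. Constant terms give $\|\theta(\pi)\|\ge|\pi|$ and $\|\theta(\pi^{-1})\|\ge|\pi|^{-1}$. The product of these norms is $1$, so both inequalities are equalities. The coefficient of $z$ then gives
$$|d\pi/dx|\,\rho\le|\pi|.$$
Total ramification gives $|\pi|=|x|^{-1/D_n}$. The divisor of $dx$ is supported at $P$, so $v_P(dx/d\pi)=2g(F_n)-2$. Thus
$$|x|^{(2g(F_n)-1)/D_n}\le\rho^{-1}.$$
Letting $\rho\to|x|^{-\kappa}$ proves (5). Together with (4), this proves the proposition. ∎

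## 3. Square fields, the field $\mathbb F_2$, and odd characteristic

Write $E_{ij}$ for the matrix units. A matrix of finite order over $\mathbb F_p[T]$ has constant trace, since its eigenvalues are roots of unity. This will verify (H2) in both examples.

### 3.1. Square $q$ and $q=2$

Take
$$X(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad Y(t)=\begin{pmatrix}1&0\\Tt&1\end{pmatrix}.$$
Hypothesis (H1) is clear, and $X(1)Y(1)$ has trace $2+T$. The matrices in (H3) are linear in $\varepsilon$, and each $t_i$ occurs with exponent at most $2$. By (2), hypothesis (H3) holds with
$$\kappa=\frac{2\max(a,b)+2}{q-1}.$$
For square $q$, take $a=b=\sqrt q$, which gives $2/\kappa=\sqrt q-1$. For $q=2$, take $a=1$ and $b=2$, which gives $2/\kappa=1/3$. This proves Theorem 1 in these cases.

Concretely, view $U$ as a $2\times2$ matrix modulo $T^n$. Its first row $(\sum u_iT^i,\sum v_iT^i)$ satisfies
$$u_0=1,\qquad v_i^q-v_i=xu_i,\qquad u_{i+1}^q-u_{i+1}=x^av_i^q.$$

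### 3.2. Odd non-square $q$

Let $a=p^m$ and $b=p^{m+1}$. Put $e=2E_{12}+E_{23}$ and $f=TE_{31}$. Take the reductions modulo $p$ of
$$X(t)=1+tf,\qquad Y(t)=\exp(te)=\begin{pmatrix}1&2t&t^2\\0&1&t\\0&0&1\end{pmatrix}.$$
Hypothesis (H1) holds, and $X(1)Y(1)$ has trace $3+T$.

We check (H3) in characteristic zero, since reduction modulo $p$ can only remove monomials. We have
$$G_kX(\varepsilon)G_k^{-1}=1+\varepsilon\,G_kfG_k^{-1},\qquad H_kY(\varepsilon)H_k^{-1}=\exp(\varepsilon\,H_keH_k^{-1}).$$
So it suffices to bound the degrees of $G_kfG_k^{-1}$ and $H_keH_k^{-1}$ by $\kappa$.

Conjugation by $X(t)$ contributes exponent at most $2$ in $t$, and conjugation by $Y(t)$ at most $4$. By (2),
$$\deg(G_kfG_k^{-1})\le\frac{4a+2}{q-1}.$$

For $H_keH_k^{-1}$ the first two exponents are smaller. Since $fef=0$,
$$X(t_1)\,e\,X(t_1)^{-1}=e+t_1T(2E_{32}-E_{21}).$$
So $t_1$ has exponent at most $1$. Next, $Y(t_2)$ commutes with $e$. The $(r,s)$ entry of $Y(t_2)E_{i+1,i}Y(-t_2)$ is zero or a constant multiple of $t_2^{1+s-r}$. So $t_2$ has exponent at most $3$. Hence
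$$\deg(H_keH_k^{-1})\le\frac{2b+4}{q-1}-\frac1a-\frac1q=\frac{b+3+(b+1)/q}{q-1}.$$

Take $\kappa$ to be the larger of these two bounds. Then $2/\kappa=\Lambda(q)$, which proves Theorem 1 for odd non-square $q$.

## 4. Odd powers of two

Let $a=2^m\ge2$, $b=2a$ and $q=2a^2$. We verify the hypotheses of Proposition 3 with
$$\kappa=\frac{3b+5}{2(q-1)}=\frac{3a+5/2}{q-1}.$$

### 4.1. The matrices

Let $\mathfrak g$ be the integral Lie algebra of type $E_6$ with a Chevalley basis [S], and let $L=\mathfrak g\otimes\mathbb Z[T]$. Give $T^ke_\alpha$ weight $\alpha+k\delta$, and give $T^kh$ weight $k\delta$ for $h$ in the Cartan subalgebra. Normalize the form on the root lattice by $(\alpha,\alpha)=2$ for roots $\alpha$, and extend it by putting $\delta$ in its radical.

Every weight $\beta$ of $L$ is either a multiple of $\delta$ or satisfies $(\beta,\beta)=2$. In the second case we call $\beta$ *real*, and write $e_\beta$ for the unique basis vector of that weight.

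The affine simple roots are the six simple roots and $\delta-\vartheta$, where $\vartheta$ is the highest root. Their diagram is a star with three arms,
$$c\;-\;\mu_i\;-\;\lambda_i\qquad(i=1,2,3).$$
Adjacent roots have inner product $-1$, and distinct nonadjacent roots are orthogonal. Also
$$\delta=3c+2\sum\mu_i+\sum\lambda_i.$$

For an affine simple root $\alpha$, put $x_\alpha(t)=\exp(t\operatorname{ad}e_\alpha)$. This Lie algebra automorphism lies in $\mathrm{GL}_{78}(\mathbb Z[T,t])$. Automorphisms belonging to orthogonal roots commute. For a real weight $\beta$, the Chevalley relations give the following rules.

- If $(\beta,\alpha)\ge0$, then $x_\alpha(t)e_\beta=e_\beta$.
- If $(\beta,\alpha)=-1$, then $x_\alpha(t)e_\beta=e_\beta\pm te_{\beta+\alpha}$.
- Otherwise $(\beta,\alpha)=-2$ and $\beta\equiv-\alpha\pmod\delta$. Then $x_\alpha(t)e_\beta$ is quadratic in $t$, with leading coefficient $\pm e_{\beta+2\alpha}$.

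On a vector of weight $k\delta$, the map $x_\alpha(t)$ adds a multiple of $te_{\alpha+k\delta}$.

Define
$$X(t)=\prod_{i=1}^3x_{\mu_i}(t),\qquad Y(t)=x_c(t^2)\prod_{i=1}^3x_{\lambda_i}(t).$$
The roots within each product are pairwise orthogonal. The map $t\mapsto t^2$ is additive modulo $2$. So the reductions of $X$ and $Y$ modulo $2$ satisfy (H1), with the basis of $\mathfrak g$ ordered by decreasing height.

Apply either product to a weight vector. By the rules above, each resulting term either adds each root of the product at most once, or adds one root twice and no other. Hence:

> **(∗)** The exponent of $t$ in $X(t)$ is at most $3$, with equality only when all three $\mu_i$ are added. The exponent in $Y(t)$ is at most $5$, with equality only when $c$ and all three $\lambda_i$ are added.

### 4.2. Verification of (H3)

In characteristic zero, any automorphism $w$ satisfies $w\,x_\alpha(\varepsilon)w^{-1}=\exp(\varepsilon\operatorname{ad}(we_\alpha))$. The root $c$ enters $Y(\varepsilon)$ with parameter $\varepsilon^2$. It therefore suffices to prove
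$$\deg(H_ke_c)\le2\kappa,\qquad\deg(H_ke_{\lambda_i})\le\kappa,\qquad\deg(G_ke_{\mu_i})\le\kappa.$$
In each case let $\prod t_j^{n_j}$ be a monomial that occurs.

*The root $c$.* By (∗) and (2), the degree is at most $(3b+5)/(q-1)=2\kappa$.

*The root $\lambda_i$.* The first factor $X(t_1)$ produces only the weights $\lambda_i$ and $\lambda_i+\mu_i$, so $n_1\le1$. Both weights pair nonnegatively with every $\lambda_j$, and their pairings with $c$ are at least $-1$. So $n_2\le2$. The degree is therefore at most
$$2\kappa-\frac2a-\frac3q=2\kappa-\frac{4a+3}q.$$
This is at most $\kappa$, because $q\ge8$ gives $q\kappa\le\frac87(3a+\frac52)\le4a+3$.

*The root $\mu_i$.* The first factor $Y(t_1)$ produces the weights $\mu_i+rc+s\lambda_i$ with $r,s\in\{0,1\}$, and $n_1=2r+s\le3$. These weights pair nonnegatively with $\mu_i$, and their pairings with the other two $\mu_j$ are at least $-1$. So $n_2\le2$.

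If $n_1=3$, the weight after the second factor has pairing $1$ with $\lambda_i$, so $n_3\le4$ by (∗). Thus $n_1\le2$ or $n_3\le4$. In both cases, comparison with (2) bounds the degree by
$$\frac{5a+3}{q-1}-\frac2b-\frac1q-\frac1{bq}=\kappa+\frac{2a+1/2}{q-1}-\frac{2a+1+1/b}{q}.$$
This is at most $\kappa$ exactly when
$$2a+1+\frac1b\le q\Bigl(\frac12+\frac1b\Bigr)=a^2+a,$$
which holds for $a\ge2$. This proves (H3).

### 4.3. Verification of (H2)

Put $B=Y(1)X(1)$, which is conjugate to $X(1)Y(1)$. We show that, for every $k\ge1$, the coefficient of $T^ke_c$ in $B^{2k}e_c$ is $\pm1$. This implies that $B$ has infinite order modulo $2$.

Expand that coefficient as a sum over sequences of intermediate weights leading from $c$ to $c+k\delta$. The sum of the three $\mu$-coordinates must increase by $6k$, and there are $2k$ factors $X(1)$. By (∗), each such factor must add all three $\mu_i$.

Let $\beta_j$ be the weight just before the $(j+1)$st factor $X(1)$. Its three $\mu$-coordinates equal $j$. Since all three $\mu_i$ can be added, the rules of §4.1 show that $\beta_j$ is real and $(\beta_j,\mu_i)=-1$ for each $i$. If its $c$-coordinate is $r$, all its $\lambda$-coordinates therefore equal $s=2j+1-r$. The condition $(\beta_j,\beta_j)=2$ becomes
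$$r^2+3j^2+3s^2-3rj-3js=1,\qquad\text{that is,}\qquad(2s-j)(2s-j-1)=0.$$
Hence $s=\lceil j/2\rceil$, and at most one sequence of weights contributes.

Write $(r;j;s)$ for $rc+j\sum\mu_i+s\sum\lambda_i$. The sequence is
$$(1;0;0)\xrightarrow{X}(1;1;0)\xrightarrow{Y}(2;1;1)\xrightarrow{X}(2;2;1)\xrightarrow{Y}(4;2;1)=c+\delta,$$
followed by its translates by multiples of $\delta$. In each of the first three steps, every added root has pairing $-1$ with the current weight. In the last step, $c$ has pairing $-2$ and is added twice. So every step has coefficient $\pm1$, which proves (H2).

Proposition 3 now gives the bound $2/\kappa=4(q-1)/(3b+5)$. This completes the proof of Theorem 1. ∎

## 5. Proof of Corollary 2

**Part 1.** Let $a=p^m$ and $b=p^{m+1}$ with $m\ge1$, and put $r=(b-1)/(a-1)>p$. The right side of (1) equals $2(q-1)/R$, where
$$R=\frac{q-1}{a-1}+\frac{q-1}{b-1}=a+b+r+\frac1r>a+b+p+\frac1p.$$
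For $p=2$, the last expression equals $(3b+5)/2$. For odd $p$, it exceeds both $4a+2$ and $b+3+(b+1)/q$. So $\Lambda(q)>2(q-1)/R$ in every case.

**Part 2.** By [TVZ], algebraic geometry codes of relative distance $\Delta$ achieve asymptotic rate $1-\Delta-1/A(q)$. The Gilbert–Varshamov rate is $1-h_q(\Delta)$, where $h_q$ is the $q$-ary entropy function. At $\Delta=(q-1)/(2q-1)$ we have $h_q(\Delta)-\Delta=\log_q(2-1/q)$. Theorem 1 gives
$$\frac1{A(125)}<\frac18<\log_{125}\frac{249}{125}.$$
So the algebraic geometry rate is strictly larger at this value of $\Delta$, and hence on an interval around it.

**Part 3.** Since $\gamma(F_n)=0$, the Jacobian of $F_n$ has no point of order $p$. So $\mathrm{Cl}^0(F_n)[p]$ is trivial for every $n$. For square $q$ we have $\Lambda(q)=A(q)$. ∎

## References

[AM] B. Anglès, C. Maire, *A note on tamely ramified towers of global function fields*, Finite Fields Appl. 8 (2002).

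[AST] N. Anbar, H. Stichtenoth, S. Tutdere, *Asymptotically good towers of function fields with small p-rank*, Finite Fields Appl. (2021).

[B] P. Beelen, *A survey on recursive towers and Ihara's constant*, arXiv:2203.03310.

[BBGS1] A. Bassa, P. Beelen, A. Garcia, H. Stichtenoth, *Towers of function fields over non-prime finite fields*, Mosc. Math. J. 15 (2015); arXiv:1202.5922.

[BBGS2] A. Bassa, P. Beelen, A. Garcia, H. Stichtenoth, *An improvement of the Gilbert–Varshamov bound over nonprime fields*, IEEE Trans. Inform. Theory 60 (2014).

[CCX] I. Cascudo, R. Cramer, C. Xing, *Torsion limits and Riemann–Roch systems for function fields and applications*, IEEE Trans. Inform. Theory 60 (2014); arXiv:1207.2936.

[CX] R. Cramer, C. Xing, *An improvement on the Hasse–Weil bound and applications to character sums, cryptography and coding*, arXiv preprint (2015).

[DM] I. Duursma, K.-H. Mak, *On lower bounds for the Ihara constants A(2) and A(3)*, Compos. Math. 149 (2013); arXiv:1102.4127.

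[DV] V. Drinfeld, S. Vlăduţ, *Number of points of an algebraic curve*, Funct. Anal. Appl. 17 (1983).

[F] J.-M. Fontaine, *Il n'y a pas de variété abélienne sur Z*, Invent. Math. 81 (1985).

[H] L. Hall-Seelig, *New lower bounds for the Ihara function for small primes*, J. Number Theory 133 (2013).

[I] Y. Ihara, *Some remarks on the number of rational points of algebraic curves over finite fields*, J. Fac. Sci. Univ. Tokyo 28 (1981).

[L] S. Lang, *Algebraic groups over finite fields*, Amer. J. Math. 78 (1956).

[LM] W.-C. W. Li, H. Maharaj, *Coverings of curves with asymptotically many rational points*, J. Number Theory 96 (2002); arXiv:math/9908152.

[S] R. Steinberg, *Lectures on Chevalley groups*, Yale University (1968).

[Te] A. Temkine, *Hilbert class field towers of function fields over finite fields and lower bounds for A(q)*, J. Number Theory 87 (2001).

[TVZ] M. Tsfasman, S. Vlăduţ, T. Zink, *Modular curves, Shimura curves, and Goppa codes, better than Varshamov–Gilbert bound*, Math. Nachr. 109 (1982).

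[Y] J.-K. Yu, *A Sato–Tate law for Drinfeld modules*, Compos. Math. 138 (2003).

[Z] T. Zink, *Degeneration of Shimura surfaces and a problem in coding theory*, Lecture Notes in Comput. Sci. 199 (1985).
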